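\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ba}{\mathbb{B}}
\newcommand{\De}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Defects of lattice harmonic maps]
{Sharp bounds on the defect set of lattice harmonic maps and ground states of the Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study energy minimizers of the classical spin $O(N)$ model on $\Z^d$ for $d\ge3$ and $N\ge 3$. For arbitrary boundary data on a ball of radius $2R$, we prove that at most $C\rho^{3}R^{d-3}$ sites of the concentric ball of radius $R$ carry a gradient larger than $1/\rho$. This is the lattice counterpart of the weak $L^3$ estimate of Naber and Valtorta, and it is sharp for $N=3$. The proof rests on a packing lemma obtained by an entropy argument, and it needs no Reifenberg theorem. Furthermore, we show that every non-constant ground state of the Heisenberg model on $\Z^3$ is a single hedgehog, with a core of universally bounded size.
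\end{abstract}

\maketitle

\section{Introduction}

We consider the defects of configurations $\sigma:\Z^d\to\Sp^{N-1}$ which minimize the energy of the classical spin $O(N)$ model,
\begin{align}\label{energy}
H(\sigma)=\sum_{b}|\nabla_b\sigma|^2,\qquad |\nabla_b\sigma|=|\sigma_x-\sigma_y|\ \text{ for } b=\{x,y\}.
\end{align}
The sum runs over the nearest neighbour bonds of $\Z^d$. We assume throughout that $d\ge3$ and $N\ge3$. The case $N=3$ is the Heisenberg model.

Let $\Omega\subset\R^d$ be open. We call $\sigma$ a \emph{minimizer in $\Omega$}, or a lattice harmonic map, if no change of finitely many spins in $\Omega$ lowers the energy. The spins outside $\Omega$ are boundary data, and nothing is assumed about them. A minimizer in $\R^d$ is a \emph{ground state}. For $\rho>0$, the \emph{defect set at scale $\rho$} is
\begin{align}\label{defect_set}
\De_\rho=\{x\in\Z^d:\ |\nabla\sigma|(x)>1/\rho\},\qquad |\nabla\sigma|(x)=\max_{y\sim x}|\sigma_y-\sigma_x|.
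\end{align}
It is empty if $\rho\le 1/2$.

\subsection{Literature review}

The earlier work relevant to us falls into three groups.

\begin{itemize}
\item[(I)] \textbf{Minimizing maps in the continuum.} Schoen and Uhlenbeck \cite{SU82} proved that the singular set has Hausdorff codimension at least three. Cheeger and Naber \cite{CN} bounded the volume of its $r$-neighbourhood by $C_\delta r^{3-\delta}$. Naber and Valtorta \cite{NV17} obtained the sharp bound $Cr^3$ and a weak $L^3$ bound for the gradient; see also \cite{NV18}. For maps from $\R^3$ to $\Sp^2$, Brezis, Coron and Lieb \cite{BCL} showed that every singularity is a hedgehog $Qx/|x|$ with $Q\in O(3)$. Almgren and Lieb \cite{AL} showed that the singularities are uniformly separated.

\item[(II)] \textbf{Discrete to continuum limits.} Convergence of discrete harmonic maps and of spin energies is studied, for example, in \cite{LL,Bartels,AC}. These results concern Sobolev convergence or $\Gamma$-convergence. They do not count defects at the lattice scale.

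\item[(III)] \textbf{Regularity on the lattice.} Garban and de Montgolfier \cite{GM} recently proved an interior H\"older estimate for $d=2$ and $N\ge3$, uniformly in the boundary data. They deduced that ground states on $\Z^2$ are constant. For $d\ge3$ they proved that the interior energy at scale $R$ is at most $CR^{d-2}$. For a minimizer in $B_{2R}$ this yields
\begin{align}\label{old_bound}
\#(\De_\rho\cap B_R)\le C\rho^2R^{d-2}.
\end{align}
\end{itemize}

To our knowledge, (\ref{old_bound}) is the best available bound for $d\ge3$. It rules out walls of defects, but it allows lines of defects in $\Z^3$. Two questions thus remain: how large can the defect set be, and what do the non-constant ground states on $\Z^3$ look like? This paper answers both.

The continuum theory does not apply directly. A lattice has no domain variations, so there is no exact monotonicity formula. Moreover, iterating a continuum estimate by compactness loses a constant factor on each block of scales, and this destroys the sharp exponent.

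\subsection{Main contributions}

Let $q$ be an integer with $3\le q\le d$. We use the following condition on continuum maps:
\begin{align}\tag{H$_q$}\label{Hq}
\text{every $0$-homogeneous minimizing map $\R^{q-1}\to\Sp^{N-1}$ is constant.}
\end{align}
It always holds for $q=3$, because a $0$-homogeneous map in $H^1_{\rm loc}(\R^2)$ is constant. Larger values of $q$ go back to \cite{SU84}, and Li \cite{Li} has established the condition for $q\le\min(N,7)$. None of our proofs depends on these two papers.

\subsubsection{Contributions for the size of the defect set}

The main result is Theorem~\ref{thm_size}. Under (\ref{Hq}), every minimizer in $B_{2R}$ satisfies
\begin{align}\label{new_bound}
\#(\De_\rho\cap B_R)\le C\rho^qR^{d-q},\qquad \forall\rho>0,
\end{align}
where $C$ depends only on $d$ and $N$. In particular, (\ref{new_bound}) holds unconditionally with $q=3$. For $N=3$ it is optimal in both $\rho$ and $R$ (Remark~\ref{rem_sharp}). Corollary~\ref{cor_gibbs} transfers it to Gibbs measures at low temperature. The proof has four steps.

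\begin{itemize}
\item Step 1. We compare $\sigma$ with continuum maps, using the projection of Hardt, Kinderlehrer and Lin \cite{HKL}, which was brought to the lattice in \cite{GM}. This gives discrete compactness and $\varepsilon$-regularity (Lemmas~\ref{lem_compact} and \ref{lem_eps}).

\item Step 2. Higher integrability makes the comparison error a negative power of the scale. We obtain a monotonicity formula whose error is summable over dyadic scales (Lemma~\ref{lem_mono}).

\item Step 3. To each ball centred at a defect we attach a $(d-q)$-plane. The distance of any point from this plane is controlled by the remainder in the monotonicity formula at that point (Lemma~\ref{lem_plane}). This is a pointwise variant of the $L^2$ subspace approximation theorem of \cite{NV17}. The proof argues by compactness and contradiction, in the manner of \cite{AvL}.

\item Step 4. A packing lemma (Lemma~\ref{lem_packing}) turns this information into (\ref{new_bound}). It replaces both the Reifenberg theorem and the inductive covering of \cite{NV17}. The idea is to observe a defect through Gaussian noise of decreasing size. A Kalman filter which follows the planes then needs only $(d-q)\log2$ units of information per dyadic scale, up to a summable error.
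\end{itemize}

The packing lemma is in the spirit of the square function bounds of Bishop and Jones \cite{BJ}. The link between information, estimation error and dimension on which it relies is well known in information theory \cite{Duncan,GSV,WV}. We have not seen it used for singular sets.

\subsubsection{Contributions for the Heisenberg model on $\Z^3$}

Let $d=N=3$. Theorem~\ref{thm_local} shows that a minimizer is close to a hedgehog around each of its defects, at all intermediate scales. Theorem~\ref{thm_ground} shows that every non-constant ground state satisfies
\begin{align*}
\Big|\sigma_x-Q\frac{x-x_0}{|x-x_0|}\Big|\le C|x-x_0|^{-\beta},\qquad \forall x\ne x_0,
\end{align*}
for some $x_0\in\Z^3$ and $Q\in O(3)$. The constants $C$ and $\beta>0$ are absolute. We do not optimize $\beta$, and we do not claim that the spins inside the core are unique.

\subsection{Structure of this paper}

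Section~2 fixes the notation, states the known results that we use, and proves the basic lattice estimates. Section~3 proves (\ref{new_bound}). Section~4 treats the Heisenberg model on $\Z^3$.

\section{Notations, known results and preliminary results}

Section~\ref{sec_notation} introduces the piecewise affine extension of a configuration. Section~\ref{sec_known} lists the results taken from the literature. Section~\ref{sec_prelim} contains lattice versions of the basic estimates of \cite{SU82,HKL}.

\subsection{Triangulation and notation}\label{sec_notation}

We write $\Sp=\Sp^{N-1}$, and $\Ba$ for the closed unit ball of $\R^N$. The open ball in $\R^d$ is $B_r(x)$, and $B_r=B_r(0)$. Unless stated otherwise, the constants $C,c>0$ depend only on $d$ and $N$. We set $r_*=100d$ and $\Delta f(x)=\sum_{y\sim x}(f_y-f_x)$.

We split each unit cube into the $d!$ simplices of the Kuhn triangulation. We denote by $u:\R^d\to\Ba$ the continuous piecewise affine extension of $\sigma$, and we put
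\[
e(x,r)=r^{2-d}\int_{B_r(x)}|\nabla u|^2 .
\]
Each simplex has diameter $\sqrt d$. Exactly one of its edges is a bond parallel to the $i$-th axis, and $\partial_iu$ is the difference of $\sigma$ along that bond. Let $T_b$ be the union of the simplices which have $b$ as an edge. For fixed $i$, the sets $T_b$ with $b$ parallel to the $i$-th axis tile $\R^d$ and are lattice translates of each other. Hence $|T_b|=1$, and
\begin{align}\label{bond_identity}
|\nabla_b\sigma|^2=\int_{T_b}|\partial_iu|^2 .
\end{align}
For unit vectors $\sigma_i$ and barycentric coordinates $\lambda_i$, we have
$1-|\sum\lambda_i\sigma_i|^2=\frac12\sum\lambda_i\lambda_j|\sigma_i-\sigma_j|^2$. Therefore
\begin{align}\label{modulus}
0\le 1-|u|\le C|\nabla u|^2\le C\qquad\text{almost everywhere}.
\end{align}
If $r\le r_*$, a simplex which meets $B_r(x)$ contains a ball of radius $cr$ lying in $B_{2r}(x)$. So for such $r$ and any $\xi\in\R^N$,
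\begin{align}\label{small_scale}
\sup_{B_r(x)}|\nabla u|^2\le C\min\Big(\fint_{B_{2r}(x)}|\nabla u|^2,\ r^{-2}\fint_{B_{2r}(x)}|u-\xi|^2\Big).
\end{align}

\subsection{Known results}\label{sec_known}

A continuum map in $H^1_{\rm loc}$ with values in $\Sp$ is \emph{minimizing} if it minimizes the Dirichlet integral under compactly supported changes. We define $e(x,r)$ for such maps by the same formula.

\begin{itemize}
\item[(K1)] (\cite{SU82,Simon}) For a minimizing map, $e(x,r)$ is non-decreasing in $r$. If it is constant, the map is $0$-homogeneous about $x$. The rescalings about $x$ subconverge strongly in $H^1_{\rm loc}$, as $r\to0$, to a $0$-homogeneous minimizing map, called a tangent map. The same holds as $r\to\infty$ for an entire map with bounded $e(x,\cdot)$. If an entire minimizing map is invariant under translations in a subspace $V$, its restriction to $V^\perp$ is minimizing.

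\item[(K2)] (\cite{BCL}) The non-constant $0$-homogeneous minimizing maps $\R^3\to\Sp^2$ are the hedgehogs $Qy/|y|$ with $Q\in O(3)$. They satisfy $e(0,r)=8\pi$. The map $y/|y|$ is the unique minimizer in $B_1$ with its own boundary values.

\item[(K3)] (\cite{Brandt,LawlerLimic}) Let $s\ge r_*/2$. If $\Delta h=0$ at the sites of $B_s(y)$, then
\[
\max_{B_{s/2}(y)}|\nabla h|^2\le Cs^{-d}\sum_{b\cap B_s(y)\neq\emptyset}|\nabla_bh|^2 .
\]
If $g$ vanishes outside $B_s(y)$, then $\sum|g|\le Cs^2\sum_{B_s(y)}|\Delta g|$. For any lattice function $f$ and any $y\in\Z^d$,
\[
|\nabla f|(y)\le C\Big(s^{-1}\osc_{B_s(y)}f+s\max_{B_s(y)}|\Delta f|\Big).
\]
\end{itemize}

\subsection{Preliminary results}\label{sec_prelim}

Fix a Lipschitz function $\zeta:[0,\infty)\to[0,1]$ with $\zeta=1$ on $[0,\frac14]$ and $\zeta=0$ on $[\frac12,\infty)$. For $a\in\R^N$ with $|a|<\frac18$, and $\xi\in\Ba\setminus\{a\}$, define
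\[
\Pi_a\xi=\frac{\xi-\zeta(|\xi|)a}{|\xi-\zeta(|\xi|)a|}.
\]
Then $\Pi_a$ is the identity on $\Sp$. We write $\fint\cdot\,da$ for the average over $|a|<\frac18$. The next lemma is the averaging argument of \cite{HKL}.

\begin{lemma}\label{lem_proj}
For $\xi,\xi'\in\Ba$ we have $\fint|\Pi_a\xi-\Pi_a\xi'|^2da\le C|\xi-\xi'|^2$. If $v$ is a $\Ba$-valued $H^1$ map on a ball, then $\Pi_av\in H^1$ for almost every $a$, and
\[
\fint|\nabla(\Pi_av)|^2da\le\big(1+C(1-|v|)\big)|\nabla v|^2\qquad\text{almost everywhere}.
\]
\end{lemma}

\begin{proof}
The denominator of $\Pi_a\xi$ equals $|\xi-a|$ if $|\xi|\le\frac14$, and is at least $\frac18$ otherwise. Since $N\ge3$, the average of its inverse square is bounded uniformly in $\xi$. The first claim follows from the inequality $\big|z/|z|-z'/|z'|\big|\le2|z-z'|/|z|$.

Replace the denominator by its maximum with $\delta$, apply the chain rule, and let $\delta\to0$. This shows that $\Pi_av\in H^1$ for almost every $a$, and that $\fint|\nabla(\Pi_av)|^2da\le C|\nabla v|^2$. This suffices where $|v|\le\frac12$. Where $|v|>\frac12$, we have $\Pi_av=v/|v|$ and $|v|^{-2}\le1+6(1-|v|)$.
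\end{proof}

\begin{lemma}\label{lem_cacc}
There is $p\in(2,3]$, depending only on $d$ and $N$, with the following property. If $\sigma$ is a minimizer in $B_{2r}(x)$, then
\begin{gather}
e(x,r)\le C\fint_{B_{2r}(x)}|u-\xi|^2\le C,\qquad\forall\xi\in\Ba,\label{cacc}\\
\int_{B_r(x)}|\nabla u|^p+\int_{B_r(x)}(1-|u|)|\nabla u|^2\le Cr^{d-p}.\label{gehring}
\end{gather}
\end{lemma}

The bound $e(x,r)\le C$ is the energy estimate of \cite{GM}.

\begin{proof}
All balls are centred at $x$. By (\ref{small_scale}), we may assume $r\ge r_*$ in (\ref{cacc}). Let $r\le s<t\le3r/2$. We claim that
\begin{align}\label{hole}
\int_{B_s}|\nabla u|^2\le C\int_{B_t\setminus B_s}|\nabla u|^2+\frac{C}{(t-s)^2}\int_{B_{2r}}|u-\xi|^2 .
\end{align}
If $t-s<8\sqrt d$, this follows from the inverse inequality on each simplex.

Otherwise, take a cut-off $0\le\eta\le1$ with $\eta=1$ on $B_{s+2\sqrt d}$, $\eta=0$ outside $B_{t-2\sqrt d}$, and $|\nabla\eta|\le2/(t-s)$. Put $w=\sigma+\eta(\xi-\sigma)$. Let $\mathcal A$ be the set of bonds with an endpoint in $B_{t-2\sqrt d}$. We compare $\sigma$ with $\Pi_aw$ and average over $a$. By Lemma~\ref{lem_proj},
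\[
\sum_{b\in\mathcal A}|\nabla_b\sigma|^2\le C\sum_{b\in\mathcal A}|\nabla_bw|^2 .
\]
By (\ref{bond_identity}), the left side is at least $\int_{B_s}|\nabla u|^2$. If $b=\{y,y'\}\in\mathcal A$ and $\nabla_bw\ne0$, then $T_b\subset B_t\setminus B_s$ and
\[
|\nabla_bw|^2\le2|\nabla_b\sigma|^2+C(t-s)^{-2}|\sigma_y-\xi|^2 .
\]
Summing over these bonds proves (\ref{hole}). Hole filling and the iteration lemma \cite[Lemma 6.1]{Giusti} give (\ref{cacc}).

Now apply (\ref{cacc}) on all smaller balls, with $\xi$ the mean of $u$. The Sobolev--Poincar\'e inequality gives a reverse H\"older inequality for $|\nabla u|$. Gehring's lemma \cite[Chapter 6]{Giusti}, the bound $e\le C$ and a covering of $B_r$ then bound the first term of (\ref{gehring}). The second term is bounded by a multiple of the first, by (\ref{modulus}).
\end{proof}

\begin{lemma}\label{lem_compare}
Let $r\ge r_*$, and let $\sigma$ be a minimizer in $B_{4r}(x)$. If $v\in H^1(B_{2r}(x);\Ba)$ equals $u$ outside $B_r(x)$, then
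\[
\int_{B_{2r}(x)}|\nabla u|^2\le\int_{B_{2r}(x)}\big(1+C(1-|v|)\big)|\nabla v|^2+Cr^{d-3}.
\]
\end{lemma}

\begin{proof}
All balls without an indicated centre are centred at $x$. Put $\ell=4\sqrt d$. By (\ref{cacc}) and averaging, there is $s\in[5r/4,7r/4]$ such that the shell $\Sigma=B_{s+\ell}\setminus B_{s-\ell}$ satisfies $\int_\Sigma|\nabla u|^2\le Cr^{d-3}$.

Let $v_a=\Pi_av$. For $z\in[0,1]^d$, define
\[
\sigma'_y=v_a(y+z)\ \text{ if } y\in B_s,\qquad \sigma'_y=\sigma_y\ \text{ otherwise}.
\]
This is an admissible competitor for almost every $(a,z)$. We average its energy over $a$ and $z$.

For a bond $\{y,y+e_i\}$ with both endpoints in $B_s$,
\[
\int_{[0,1]^d}|\sigma'_{y+e_i}-\sigma'_y|^2dz\le\int_0^1\!\int_{[0,1]^d}|\partial_iv_a(y+z+te_i)|^2\,dz\,dt .
\]
The unit cubes at distinct sites do not overlap. By Lemma~\ref{lem_proj}, these bonds therefore contribute at most $\int_{B_{s+\ell}}(1+C(1-|v|))|\nabla v|^2$.

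For a bond $\{y,y'\}$ with $y\in B_s$ and $y'\notin B_s$, we have $v(y+z)=u(y+z)$ and $\sigma_{y'}=\Pi_au(y')$. By Lemma~\ref{lem_proj}, its contribution is at most
\[
C\sup_z|u(y+z)-u(y')|^2\le C\int_{B_{2\sqrt d+1}(y)}|\nabla u|^2 .
\]
The sum over all such bonds is at most $C\int_\Sigma|\nabla u|^2$.

The energy of $\sigma$ on the bonds meeting $B_s$ is at least $\int_{B_{s-\ell}}|\nabla u|^2$. We use minimality, and add the energy of $u$ on $B_{2r}\setminus B_{s-\ell}$ to both sides. Since $v=u$ there, the lemma follows.
\end{proof}

\begin{lemma}[Discrete compactness]\label{lem_compact}
Let $r_j\to\infty$, and let $\sigma^j$ be a minimizer in $B_{4r_j}(x_j)$ with extension $u_j$. Then a subsequence of $U_j=u_j(x_j+r_j\,\cdot)$ converges strongly in $H^1_{\rm loc}(B_1)$ to a minimizing map $U:B_1\to\Sp$.
\end{lemma}

\begin{proof}
By (\ref{gehring}), a subsequence converges to some $U$, weakly in $W^{1,p}(B_2)$ and strongly in $L^2(B_2)$. By (\ref{modulus}), $|U|=1$.

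Let $t<1$, and let $v\in H^1(B_2;\Sp)$ equal $U$ outside $B_t$. For $0<\delta<1-t$, take a cut-off $0\le\eta\le1$ with $\eta=1$ on $B_t$, $\eta=0$ outside $B_{t+\delta}$, and $|\nabla\eta|\le2/\delta$. We apply the rescaled Lemma~\ref{lem_compare} to $v_j=\eta v+(1-\eta)U_j$.

On $B_t$ we have $|v_j|=1$. Outside $B_{t+\delta}$ we have $v_j=U_j$, and $\int_{B_2}(1-|U_j|)|\nabla U_j|^2\le Cr_j^{2-p}$ by (\ref{gehring}). In the remaining annulus, H\"older's inequality gives
\[
\int_{B_{t+\delta}\setminus B_t}|\nabla v_j|^2\le C\delta^{1-2/p}+C\delta^{-2}\|U_j-U\|_{L^2(B_2)}^2 .
\]
Letting $j\to\infty$ and then $\delta\to0$, we obtain
\[
\limsup_{j\to\infty}\int_{B_t}|\nabla U_j|^2\le\int_{B_t}|\nabla v|^2 .
\]
The choice $v=U$ gives strong convergence. General $v$ then gives minimality.
\end{proof}

\begin{lemma}[$\varepsilon$-regularity]\label{lem_eps}
There is $\varepsilon_0>0$, depending only on $d$ and $N$, with the following property. If $r\ge r_*$, $\sigma$ is a minimizer in $B_r(x)$, and $e(x,r)\le\varepsilon_0$, then $|\nabla\sigma|\le24/r$ at all sites of $B_{r/4}(x)$.
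\end{lemma}

\begin{proof}
Minimality with respect to the single spin $\sigma_y$ shows that $\Delta\sigma(y)$ is parallel to $\sigma_y$. Taking the scalar product with $\sigma_y$, we get
\begin{align}\label{EL}
|\Delta\sigma(y)|=\tfrac12\sum_{y'\sim y}|\sigma_{y'}-\sigma_y|^2,\qquad \forall y\in \Z^d\cap B_r(x).
\end{align}

Step 1. Let $B_s(y)\subset B_r(x)$ with $s\ge r_*$, and put $e=e(y,s)$. Write $\sigma=h+g$, where $h$ is discrete harmonic in $B_{s/2}(y)$ and $g=0$ outside this ball. On the bonds meeting this ball, $h$ and $g$ both have energy at most $s^{d-2}e$. By (K3), (\ref{EL}) and the discrete Sobolev inequality,
\[
s^{-d}\sum|g|\le Ce,\qquad \Big(s^{-d}\sum|g|^{\frac{2d}{d-2}}\Big)^{\frac{d-2}{2d}}\le Ce^{1/2}.
\]
Interpolation gives $s^{-d}\sum|g|^2\le Ce^{1+2/(d+2)}$. By (K3), we also have $|\nabla h|\le Ce^{1/2}/s$ in $B_{s/4}(y)$.

We use (\ref{cacc}) with $\xi\in\Ba$ the value of $h$ at a site nearest to $y$. For small $\theta$ with $\theta s\ge1$, this gives
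\[
e(y,\theta s)\le C\theta^2e+C\theta^{-d}e^{1+2/(d+2)} .
\]
Fix $\theta$ with $C\theta\le\frac12$. Then $e(y,\theta s)\le\theta e(y,s)$ whenever $e(y,s)$ is small enough and $s\ge\max(r_*,1/\theta)$.

We iterate this from $s=r/2$, and use (\ref{small_scale}) below the lattice scale. For small $\varepsilon_0$ we obtain
\[
e(y,s)\le C\varepsilon_0\,s/r,\qquad\forall y\in B_{r/2}(x),\ 0<s\le r/2 .
\]
By Morrey's lemma, $\omega:=\osc_{B_{r/2}(x)}u\le C\varepsilon_0^{1/2}$.

Step 2. Put $\delta(y)=r/3-|y-x|$. Let $y_0$ maximize $\delta\,|\nabla\sigma|$ over the sites of $B_{r/3}(x)$, and put $G=|\nabla\sigma|(y_0)\le\omega$. Suppose that $\delta(y_0)G\ge2$.

Let $\kappa\in(0,1)$ and $s=\kappa/G$. Then $s\le\delta(y_0)/2$, so $|\nabla\sigma|\le2G$ in $B_s(y_0)$. Also $s\ge r_*$ if $\omega\le\kappa/r_*$. By (K3) and (\ref{EL}),
\[
G\le C(\omega/s+sG^2)=C(\omega/\kappa+\kappa)G .
\]
This is impossible if we first choose $\kappa$ small and then $\varepsilon_0$ small. Hence $\delta\,|\nabla\sigma|<2$. Since $\delta\ge r/12$ in $B_{r/4}(x)$, the lemma follows.
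\end{proof}

If $\De_\rho\neq\emptyset$, then $\rho>1/2$. So Lemma~\ref{lem_eps} has the following consequence. If $\sigma$ is a minimizer in $B_s(x)$, then
\begin{align}\label{lower}
x\in\De_\rho\ \text{ and }\ s\ge2r_*\rho\quad\Longrightarrow\quad e(x,s)>\varepsilon_0 .
\end{align}

\section{Size of the defect set}

The main result of this section is Theorem~\ref{thm_size}. Section~\ref{sec_mono} prepares the analytic input. Section~\ref{sec_pack} proves the packing lemma, which does not involve harmonic maps.

\subsection{Monotonicity and approximating planes}\label{sec_mono}

Fix a smooth non-increasing function $\psi:[0,\infty)\to[0,\infty)$ with $\psi'=-1$ on $[0,1]$ and $\psi=0$ on $[3,\infty)$. Define
\begin{align*}
\Theta(x,r)&=r^{2-d}\int\psi\Big(\frac{|y-x|^2}{r^2}\Big)|\nabla u(y)|^2dy,\\
W(x,r)&=r^{-d}\int_{B_r(x)}|(y-x)\cdot\nabla u(y)|^2dy .
\end{align*}
We put $\alpha=(p-2)/2$, with $p$ from Lemma~\ref{lem_cacc}.

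\begin{lemma}\label{lem_mono}
If $r\ge r_*$ and $\sigma$ is a minimizer in $B_{8r}(x)$, then
\begin{align}\label{mono}
r\,\partial_r\Theta(x,r)\ge4W(x,r)-Cr^{-\alpha}.
\end{align}
Consequently,
\begin{align}\label{budget}
\int_{r_*}^rW(x,s)\frac{ds}{s}\le C .
\end{align}
\end{lemma}

\begin{proof}
We take $x$ as the origin of coordinates. Let $X(y)=\psi(|y|^2/r^2)\,y$. This field is supported in $B_{2r}$, and $|\nabla X|\le C$. For $|t|\le c$, the map $v_t=u\circ({\rm id}+tX)^{-1}$ has values in $\Ba$ and equals $u$ outside $B_{2r}$. A change of variables and (\ref{cacc}) give
\[
\int_{B_{4r}}|\nabla v_t|^2=\int_{B_{4r}}|\nabla u|^2+tI+O(t^2r^{d-2}),
\]
where
\[
I=\int\Big(|\nabla u|^2\operatorname{div}X-2\sum_{i,j}\partial_iu\cdot\partial_ju\ \partial_iX_j\Big).
\]
The same change of variables and (\ref{gehring}) give $\int_{B_{4r}}(1-|v_t|)|\nabla v_t|^2\le Cr^{d-p}$. We apply Lemma~\ref{lem_compare} with radius $2r$ and both signs of $t$. Since $p\le3$,
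\[
|t|\,|I|\le C(t^2r^{d-2}+r^{d-p}).
\]
The choice $|t|=cr^{-\alpha}$ yields $|I|\le Cr^{d-2-\alpha}$.

Now $\partial_iX_j=\psi\,\delta_{ij}+2\psi'y_iy_j/r^2$. Inserting this into $I$ and differentiating $\Theta$, we find
\[
r\,\partial_r\Theta=-r^{2-d}I-4r^{-d}\int\psi'(|y|^2/r^2)\,|y\cdot\nabla u|^2dy .
\]
This proves (\ref{mono}). Finally $0\le\Theta\le C$ by (\ref{cacc}), so integration gives (\ref{budget}).
\end{proof}

\begin{lemma}\label{lem_plane}
Assume (\ref{Hq}), and put $k=d-q$. There is $K\ge2r_*$, depending only on $d$ and $N$, with the following property. Let $x\in\De_\rho$ and $r\ge K\rho$, and let $\sigma$ be a minimizer in $B_{4r}(x)$. Then there is an affine $k$-plane $L(x,r)$ such that
\begin{align}\label{plane}
\frac{\dist(y,L(x,r))^2}{r^2}\le C\Big(\frac sr\Big)^dW(y,s),\qquad\forall y\in\R^d,\ s\ge r+|x-y| .
\end{align}
\end{lemma}

\begin{proof}
Let $0\le\lambda_1\le\dots\le\lambda_d$ be the eigenvalues of the matrix
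\[
M_{ij}=r^{2-d}\int_{B_r(x)}\partial_iu\cdot\partial_ju .
\]
We claim that $\lambda_{k+1}\ge c$ if $K$ is large enough.

If not, there are examples with $r_j/\rho_j\to\infty$ and $\lambda_{k+1}\to0$. Since $\rho_j>1/2$, we have $r_j\to\infty$. Let $U$ be the limit given by Lemma~\ref{lem_compact}. Along a further subsequence, the spans of the first $k+1$ eigenvectors converge to a subspace $V$ of dimension $k+1$. The derivatives of $U$ along $V$ vanish in $B_1$.

By (\ref{lower}) and strong convergence, $U$ satisfies $e(0,s)\ge\varepsilon_0$ for all $s<1$. So a tangent map of $U$ at $0$ is non-constant and invariant under $V$. By (K1), its restriction to $V^\perp$ is a non-constant $0$-homogeneous minimizing map on $\R^{q-1}$. This contradicts (\ref{Hq}) and proves the claim.

The function
\[
F(y)=r^{2-d}\int_{B_r(x)}|(z-y)\cdot\nabla u(z)|^2dz
\]
is a non-negative quadratic polynomial in $y$ with Hessian $2M$. It therefore attains its minimum at some point $y_0$. Let $L(x,r)$ be the plane through $y_0$ spanned by the first $k$ eigenvectors of $M$. Then
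\[
F(y)=F(y_0)+M(y-y_0)\cdot(y-y_0)\ge\lambda_{k+1}\dist(y,L(x,r))^2 .
\]
Since $B_r(x)\subset B_s(y)$, we also have $F(y)\le r^{2-d}s^dW(y,s)$.
\end{proof}

\subsection{A packing lemma}\label{sec_pack}

\begin{lemma}\label{lem_packing}
Let $0\le k\le d$ and $J\ge1$ be integers, and let $r_j=2^{-j}r_0$ with $r_0>0$. Let $S\subset B_{r_0}$ be a set whose points are at mutual distance at least $r_J$. Suppose that an affine $k$-plane $L_j(x)$ is given for each $x\in S$ and $1\le j\le J$. For $y\in S$ and $t\ge1$, put
\[
f_j(y,t)=\max\big\{r_j^{-2}\dist(y,L_j(x))^2:\ x\in S,\ |x-y|\le tr_j\big\}.
\]
If
\begin{align}\label{pack_hyp}
\sum_{j=1}^Jf_j(y,t)\le\Lambda t^d,\qquad\forall y\in S,\ t\ge1,
\end{align}
then $\#S\le Ce^{C\Lambda}2^{kJ}$, where $C$ depends only on $d$.
\end{lemma}

\begin{remark}
The planes for different $x$ and $j$ need not be related in any way, and $\Lambda$ need not be small.
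\end{remark}

\begin{proof}
We may assume $S\neq\emptyset$. Let $\pi:\R^d\to S$ be a measurable nearest point map. We denote by $\mathcal N(m,A)$ the Gaussian law with mean $m$ and covariance $A$. We denote by $D(\cdot\,\|\,\cdot)$ the relative entropy.

Step 1. We define probability measures on sequences $(\xi_0,\dots,\xi_J)$ of points of $\R^d$. For $y\in S$, let $\mu_y$ be the law under which the $\xi_j$ are independent with laws $\mathcal N(y,r_j^2I)$.

Next we define one reference law $\nu$, which does not depend on $y$. Put $z_0=0$. For $j=1,\dots,J$, define the following functions of the sequence recursively:
\begin{itemize}
\item $L_j=L_j(\pi(\xi_{j-1}))$, and $P_j$ is the orthogonal projection onto the linear subspace parallel to $L_j$;
\item $m_j$ is the point of $L_j$ nearest to $z_{j-1}$;
\item $z_j=m_j+\frac34P_j(\xi_j-m_j)$.
\end{itemize}
Note that $L_j$, $P_j$ and $m_j$ depend only on $\xi_0,\dots,\xi_{j-1}$. Under $\nu$, let $\xi_0$ have law $\mathcal N(0,r_0^2I)$. Given $\xi_0,\dots,\xi_{j-1}$, let $\xi_j$ have law $\mathcal N(m_j,r_j^2(I+3P_j))$. All the measures $\mu_y$ and $\nu$ have positive densities.

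Step 2. Fix $y\in S$. All expectations in this step are taken under $\mu_y$, and $\E_{j-1}$ is the expectation given $\xi_0,\dots,\xi_{j-1}$. We have the orthogonal decomposition
\[
y-m_j=a_j+n_j,\qquad a_j=P_j(y-z_{j-1}),\qquad P_jn_j=0,\qquad |n_j|=\dist(y,L_j).
\]
The relative entropy of the two conditional laws of $\xi_j$ is
\begin{align*}
D_j&=D\big(\mathcal N(y,r_j^2I)\,\big\|\,\mathcal N(m_j,r_j^2(I+3P_j))\big)\\
&=k\log2-\frac{3k}8+\frac{|a_j|^2}{8r_j^2}+\frac{|n_j|^2}{2r_j^2}.
\end{align*}
Write $\xi_j=y+r_jG_j$, where the $G_j$ are independent standard Gaussian vectors. Then
\[
y-z_j=\tfrac14a_j+n_j-\tfrac34r_jP_jG_j .
\]
Hence $V_j=\frac23r_j^{-2}|y-z_j|^2$ satisfies
\[
\E_{j-1}V_j=\frac{|a_j|^2}{24r_j^2}+\frac{2|n_j|^2}{3r_j^2}+\frac{3k}8 .
\]
Since $r_{j-1}=2r_j$, we have $|a_j|^2/(6r_j^2)\le V_{j-1}$. Adding the formulas for $D_j$ and $\E_{j-1}V_j$, we obtain
\begin{align}\label{one_step}
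D_j+\E_{j-1}V_j\le k\log2+V_{j-1}+\frac{7|n_j|^2}{6r_j^2}.
\end{align}
We take expectations and sum over $j$. The terms $V_j$ telescope, and $V_0\le\frac23$. The variable $\xi_0$ contributes the entropy $|y|^2/(2r_0^2)\le\frac12$. By the chain rule for relative entropy,
\[
D(\mu_y\,\|\,\nu)\le2+kJ\log2+\frac76\sum_{j=1}^J\E\frac{|n_j|^2}{r_j^2}.
\]
Since $y\in S$, the nearest point map satisfies
\[
|\pi(\xi_{j-1})-y|\le2|\xi_{j-1}-y|=4r_j|G_{j-1}| .
\]
Therefore $r_j^{-2}|n_j|^2\le f_j(y,1+4|G_{j-1}|)$. All the $G_j$ have the same law. So by (\ref{pack_hyp}), the last sum is at most $\Lambda\,\E(1+4|G_0|)^d\le C\Lambda$. We conclude that
\begin{align}\label{entropy}
D(\mu_y\,\|\,\nu)\le2+kJ\log2+C\Lambda,\qquad\forall y\in S.
\end{align}

Step 3. Put $\chi_y=\exp(-|\xi_J-y|^2/r_J^2)$. Since $S$ is $r_J$-separated, $\sum_{y\in S}\chi_y\le C$ pointwise. By Jensen's inequality,
\[
\int\chi_y\,d\nu=\int\chi_y\frac{d\nu}{d\mu_y}\,d\mu_y\ge\exp\big(-d-D(\mu_y\,\|\,\nu)\big).
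\]
Summing over $y\in S$ and using (\ref{entropy}) proves the lemma.
\end{proof}

\subsection{The sharp bound on the defect set}

\begin{theorem}\label{thm_size}
Let $N\ge3$ and $3\le q\le d$, and assume (\ref{Hq}), which is automatic for $q=3$. There is $C=C(d,N)$ such that the following holds for all $R\ge1$ and all minimizers $\sigma$ in $B_{2R}$. For $0<\rho\le R$, the set $\De_\rho\cap B_R$ can be covered by $C(R/\rho)^{d-q}$ balls of radius $\rho$. Moreover,
\begin{align}\label{size}
\#(\De_\rho\cap B_R)\le C\rho^qR^{d-q},\qquad\forall\rho>0.
\end{align}
\end{theorem}

\begin{remark}
The restriction $N\ge3$ is necessary. For $N=2$ there is a non-constant ground state on $\Z^2$ \cite{GM}. Extended constantly in the other variables, it has at least $cR^{d-2}$ sites in $\De_\rho\cap B_R$ for a suitable fixed $\rho$ and all large $R$.
\end{remark}

\begin{proof}
We may assume $\rho>1/2$. Put $r_0=R/65$. If $r_0<2K\rho$, both claims follow from the trivial bounds for the whole ball $B_R$. So we assume $r_0\ge2K\rho$.

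We cover $B_R$ by $C$ balls of radius $r_0$ centred in $B_R$. We treat one of them, and take its centre as the origin of coordinates. Then $\sigma$ is a minimizer in $B_{65r_0}$.

Let $r_j=2^{-j}r_0$, and choose $J\ge1$ with $K\rho\le r_J<2K\rho$. Note that $r_J\ge r_*$. Let $S$ be a maximal $r_J$-separated subset of $\De_\rho\cap B_{r_0}$. For $x\in S$, let $L_j(x)=L(x,r_j)$ be the plane of Lemma~\ref{lem_plane}, which has dimension $k=d-q$.

We verify (\ref{pack_hyp}). Fix $y\in S$ and $t\ge1$, and put $s_j=(1+t)r_j$.

If $s_j\le4r_0$, we use (\ref{plane}) with $s=s_j$. Since $W(y,s_j)\le2^dW(y,s)$ for $s_j\le s\le2s_j$, we get
\[
f_j(y,t)\le Ct^d\int_{s_j}^{2s_j}W(y,s)\frac{ds}s .
\]
The intervals $[s_j,2s_j]$ do not overlap, and they lie in $[r_*,8r_0]$. By (\ref{budget}), these indices contribute at most $Ct^d$.

If $s_j>4r_0$, we use (\ref{plane}) with $s=4r_0$. This is allowed because $S\subset B_{r_0}$. By (\ref{cacc}), $W(y,4r_0)\le C$, so $f_j(y,t)\le C(4r_0/r_j)^d$. These bounds form a geometric progression, and $4r_0/r_j<1+t$. So these indices also contribute at most $Ct^d$.

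Thus (\ref{pack_hyp}) holds with $\Lambda\le C$. Lemma~\ref{lem_packing} gives
\[
\#S\le C2^{kJ}\le C(R/\rho)^{d-q}.
\]
By maximality, the balls of radius $2K\rho$ centred in $S$ cover $\De_\rho\cap B_{r_0}$. Each of them is covered by $C$ balls of radius $\rho$, and each contains at most $C\rho^d$ sites. This proves both claims.
\end{proof}

For $T>0$ and boundary data $\tau$, let $\mathbb P_{T,R}^\tau$ be the Gibbs measure of the spins in $B_{2R}$. Its density with respect to the product of uniform measures is proportional to $e^{-H/T}$, where $H$ is summed over the bonds meeting $B_{2R}$. The following corollary sharpens the low temperature bound of \cite{GM} for $d\ge3$ and $N\ge3$.

\begin{corollary}\label{cor_gibbs}
Under the assumptions of Theorem~\ref{thm_size}, there is $C'=C'(d,N)$ such that for all $R\ge1$ and $\rho>0$,
\[
\lim_{T\to0}\ \sup_\tau\ \mathbb P_{T,R}^\tau\big(\#(\De_\rho\cap B_R)>C'\rho^qR^{d-q}\big)=0 .
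\]
\end{corollary}

\begin{proof}
Only finitely many spins are involved, so the space of pairs $(\tau,\sigma)$ is compact. Take $C'=2^qC$, with $C$ from (\ref{size}). Let $\mathcal K$ be the closed set of pairs for which $|\nabla\sigma|\ge1/\rho$ at more than $C'\rho^qR^{d-q}$ sites of $B_R$. By (\ref{size}) with $2\rho$ in place of $\rho$, the set $\mathcal K$ contains no minimizer.

The minimal energy depends continuously on $\tau$. So on $\mathcal K$ the energy exceeds it by at least some $2\delta>0$. Since $H$ is Lipschitz, the configurations with energy within $\delta$ of the minimum have product measure at least some $m>0$, uniformly in $\tau$. The probability in question is therefore at most $m^{-1}e^{-\delta/T}$.
\end{proof}

\section{The Heisenberg model in three dimensions}

In this section $d=N=3$. Theorem~\ref{thm_local} describes a minimizer near a defect, and Theorem~\ref{thm_ground} describes the ground states. We put
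\[
\Theta_0=8\pi\int_0^\infty\psi(s^2)\,ds,
\]
which is the value of $\Theta(0,r)$ for a hedgehog.

\subsection{Structure of a minimizer near a defect}

The next theorem is a lattice counterpart of the separation theorem of \cite{AL}.

\begin{theorem}\label{thm_local}
There is an absolute constant $C_0$ with the following property. For all $\rho,\delta>0$ there is $A=A(\rho,\delta)$ such that the following holds. Let $x_0\in\De_\rho$ and $r\ge A$, and let $\sigma$ be a minimizer in $B_{Ar}(x_0)$. Then $|\Theta(x_0,r)-\Theta_0|\le\delta$, and there is $Q\in O(3)$ such that
\[
\Big|u(x_0+y)-Q\frac y{|y|}\Big|\le\delta,\qquad \forall\, r/2\le|y|\le2r .
\]
Moreover, $|\nabla\sigma|(x)\le C_0/r$ at all sites with $r/2\le|x-x_0|\le2r$.
\end{theorem}

\begin{remark}
Let $\sigma$ be a minimizer in $B_{2R}$, and put $A=A(\rho,1)$. By the last assertion, two points of $\De_\rho\cap B_R$ are either closer than $\max(A,C_0\rho)$ or farther apart than $R/A$.
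\end{remark}

\begin{proof}
Fix $s_0\in(0,\frac18)$ such that a hedgehog satisfies $e(y,s_0)\le\varepsilon_0/2$ for $\frac14\le|y|\le4$. Put $C_0=24/s_0$.

Suppose that the conclusion fails for $A=j$, with data $\sigma^j$, $x_j$ and $r_j\ge j$. We apply Lemma~\ref{lem_compact} on balls of increasing radii and take a diagonal subsequence. Then $U_j=u_j(x_j+r_j\,\cdot)$ converges strongly in $H^1_{\rm loc}(\R^3)$ to an entire minimizing map $U$. By (\ref{cacc}) and (\ref{lower}), $U$ satisfies $\varepsilon_0\le e(0,s)\le C$ for all $s>0$.

By (K1) and (K2), the tangent maps of $U$ at $0$ and at infinity are hedgehogs. So $e(0,s)$ tends to $8\pi$ both as $s\to0$ and as $s\to\infty$. By monotonicity it is constant. Hence $U$ is $0$-homogeneous, and $U=Qy/|y|$ for some $Q\in O(3)$.

Strong convergence gives $\Theta(x_j,r_j)\to\Theta_0$. Next, we cover $\{\frac14\le|y|\le4\}$ by finitely many balls of radius $s_0/4$ centred in this set. For large $j$, Lemma~\ref{lem_eps} applies on the corresponding balls of radius $s_0r_j$. It gives $|\nabla\sigma^j|(x)\le C_0/r_j$ for $r_j/4\le|x-x_j|\le4r_j$.

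So the maps $U_j$ are uniformly Lipschitz on $\{\frac12\le|y|\le2\}$, and they converge uniformly there. All the conclusions therefore hold for large $j$, which is a contradiction.
\end{proof}

\subsection{Ground states}

We will use the following observation twice. Suppose that $u\neq0$ on the boundary of a ball, and that $u/|u|$ has non-zero degree there. Then $u$ vanishes at a point of some simplex meeting the ball. The vertices of this simplex are joined by a path of three bonds, so one of these bonds has $|\nabla_b\sigma|\ge\frac13$. In particular,
\begin{align}\label{degree}
\De_4\text{ contains a site within distance $2$ of the ball.}
\end{align}

\begin{theorem}\label{thm_ground}
There are absolute constants $C,\beta>0$ with the following property. For every non-constant ground state $\sigma:\Z^3\to\Sp^2$, there are $x_0\in\Z^3$ and $Q\in O(3)$ such that for all $x\neq x_0$,
\begin{align}\label{hedgehog}
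\Big|\sigma_x-Q\frac{x-x_0}{|x-x_0|}\Big|\le\frac C{|x-x_0|^{\beta}},\qquad|\nabla\sigma|(x)\le\frac C{|x-x_0|}.
\end{align}
Non-constant ground states exist.
\end{theorem}

\begin{remark}[Sharpness of Theorem~\ref{thm_size} for $N=3$]\label{rem_sharp}
Let $\sigma$ be a non-constant ground state on $\Z^3$. By (\ref{lower}) and (\ref{gehring}), for large $s$,
\[
\int_{B_s}|\nabla u|^2\ge cs,\qquad\int_{B_s}|\nabla u|^p\le Cs^{3-p}.
\]
By H\"older's inequality, $|\nabla u|>c/s$ on a fixed fraction of $B_s$. Taking $s$ to be a small multiple of $\rho$, we get $\#(\De_\rho\cap B_{\rho/2})\ge c\rho^3$ for large $\rho$.

Now extend $\sigma$ to $\Z^d$, constantly in the other variables. The extension is a ground state, because it minimizes the energy in each three dimensional slice and has no energy between slices. It satisfies $\#(\De_\rho\cap B_R)\ge c\rho^3R^{d-3}$ for all large $\rho\le R$.
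\end{remark}

\begin{proof}
We divide the proof into three steps.

Step 1. We choose the centre. Since $\sigma$ is not constant, some $\De_\rho$ is non-empty. By Theorem~\ref{thm_local} with $\delta=\frac12$, the map $u/|u|$ has degree $\pm1$ on a large sphere. By (\ref{degree}), there is a site $x_0\in\De_4$. We translate it to $0$.

We apply Theorem~\ref{thm_local} again, now with $\rho=4$. It provides an absolute radius $R_0\ge r_*$ such that
\begin{align}\label{far}
|\nabla u(y)|\le C/|y|,\qquad|u(y)|\ge\tfrac12,\qquad\forall\,|y|\ge R_0,
\end{align}
and $u/|u|$ has degree $\pm1$ on $\partial B_s$ for all $s\ge R_0$. It also gives the second bound in (\ref{hedgehog}). Finally, letting $\delta\to0$, we see that $\Theta(0,r)\to\Theta_0$ as $r\to\infty$, and that the uniform distance from $u(r\,\cdot)|_{\Sp^2}$ to the compact set $\{\omega\mapsto Q\omega:Q\in O(3)\}$ tends to zero.

Step 2. We prove the rate. We split $\nabla u$ into its radial part $\partial_\nu u$ and its tangential part $\nabla_\tau u$. A Lipschitz map of degree $\pm1$ from a round sphere to $\Sp^2$ has Dirichlet integral at least $8\pi$. We apply this to $u/|u|$. By (\ref{modulus}) and (\ref{far}),
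\[
\int_{\partial B_s}|\nabla_\tau u|^2\ge8\pi\min_{\partial B_s}|u|^2\ge8\pi-Cs^{-2},\qquad\forall s\ge R_0 .
\]
We integrate this against $r^{-1}\psi(s^2/r^2)\,ds$. Since $\psi\ge c$ on $[0,1]$, we get for $r\ge R_0$
\[
\Theta(0,r)\ge\Theta_0-\frac Cr+\frac cr\int_{B_r\setminus B_{R_0}}|\partial_\nu u|^2 .
\]
On the other hand, integrating (\ref{mono}) from $r$ to $\infty$ gives $\Theta(0,r)\le\Theta_0+Cr^{-\alpha}$. Therefore
\[
\int_{B_r\setminus B_{R_0}}|\partial_\nu u|^2\le Cr^{1-\alpha}.
\]
For $R_0\le r\le r'\le2r$, the Cauchy--Schwarz inequality now yields
\[
\|u(r'\,\cdot)-u(r\,\cdot)\|_{L^2(\Sp^2)}^2\le\frac1r\int_{B_{2r}\setminus B_r}|\partial_\nu u|^2\le Cr^{-\alpha}.
\]
Summing over dyadic radii shows that $u(r\,\cdot)$ converges in $L^2(\Sp^2)$, with error at most $Cr^{-\alpha/2}$. By Step 1, the limit is $\omega\mapsto Q\omega$ for some $Q\in O(3)$.

By (\ref{far}), the differences $g_r(\omega)=u(r\omega)-Q\omega$ are uniformly bounded and uniformly Lipschitz on $\Sp^2$. Hence
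\[
\|g_r\|_{L^\infty(\Sp^2)}^4\le C\|g_r\|_{L^2(\Sp^2)}^2\le Cr^{-\alpha}.
\]
This proves (\ref{hedgehog}) with $\beta=\alpha/4$. For $|x|<R_0$, both bounds hold after enlarging $C$.

Step 3. We prove existence. Let $\sigma^0_x=x/|x|$ for $x\ne0$, with any value at $0$, and let $u^0$ be its extension. For $|y|\ge4$ we have $|\nabla u^0-\nabla(y/|y|)|\le C|y|^{-2}$.

Let $\sigma^R$ be a minimizer in $B_R$ which equals $\sigma^0$ outside $B_R$, and let $u_R$ be its extension. By (\ref{bond_identity}), for large $R$,
\[
\int_{B_{2R}}|\nabla u_R|^2\le\int_{B_{2R}}|\nabla u^0|^2\le16\pi R+C\log R .
\]
So the maps $u_R(R\,\cdot)$ are bounded in $H^1(B_2)$. Any weak limit is $\Sp^2$-valued by (\ref{modulus}), equals $y/|y|$ outside $B_1$, and has energy at most $16\pi$. By (K2), it equals $y/|y|$. The energies converge, so the convergence is strong.

As in the proof of Theorem~\ref{thm_local}, Lemma~\ref{lem_eps} shows that the convergence is uniform on $\partial B_{1/2}$. By (\ref{degree}), for large $R$ there is a site $x_R\in B_{R/2+2}$ with $|\nabla\sigma^R|(x_R)>\frac14$.

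A subsequence of the translates $\sigma^R_{x_R+\,\cdot}$ converges pointwise as $R\to\infty$. Minimality under finite changes passes to the limit, so the limit is a ground state. It satisfies $|\nabla\sigma|(0)\ge\frac14$, so it is not constant.
\end{proof}

\end{document}
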